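# A Truncated Theta Integral and the 6-Selmer Groups of Elliptic Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the truncated integral of the theta series for $SL_3(K)$ acting on triples of skew-Hermitian matrices, as the quadratic field $K$ varies. This representation lies far outside Weil's range of convergence. We bound the integral by Siegel's mean value, and we control the part removed by truncation through the geometry of elliptic normal sextics. It follows that, outside a set of density zero, the 6-Selmer groups of elliptic curves over $\mathbb Q$ have average size at most the conjectured value 12.

## 0. Introduction

Let a reductive group $G$ over $\mathbb Q$ act on a vector space $V$, and write $[G]=G(\mathbb Q)\backslash G(\mathbb A)$. A test function $\Phi$ on $V(\mathbb A)$ has a theta series
$$\Theta(h)=\sum_{v\in V(\mathbb Q)}\Phi(h^{-1}v),$$
whose integral over $[G]$ is a weighted count of orbits. Weil [20] studied this integral when $V$ is small enough for it to converge. Levy [16] treated arbitrary $V$ by Arthur's truncation, with two aims in view: Siegel–Weil formulas beyond Weil's range, and the orbit counts encoded in Shintani zeta functions. In [16] the group is fixed and the constant term of the truncated integral is not evaluated. Here we let the group run through its rational forms. We obtain an inequality of Siegel–Weil type, and apply it to a counting problem that no fixed representation is known to reach.

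Order the elliptic curves $y^2=x^3+Ax+B$, with $A,B$ integral and minimal, by the height $\max(4|A|^3,27B^2)$. Bhargava and Shankar conjectured that the average size of the $n$-Selmer group is the sum of the divisors of $n$, and proved this for $n\le5$ in [3]–[6]; see also [17]. To our knowledge no bound for the average is known over $\mathbb Q$ for any $n\ge6$, even on a set of density one. Since $\mathrm{Sel}_6=\mathrm{Sel}_2\times \mathrm{Sel}_3$, the case $n=6$ asserts that the sizes of these two groups are uncorrelated. The known moments, including the second moment of $|\mathrm{Sel}_2|$ in [7], do not bound the mean of their product.

We prove (Theorem 4.2) that **there is a set of elliptic curves of density one on which**
$$\limsup\ \operatorname{Avg}\,|\mathrm{Sel}_6(E)|\le 12 .$$
Consequently the curves of rank at least $r$ have upper density $O(6^{-r})$; the 5-Selmer average gives $O(5^{-r})$. The theorem falls short of the full conjecture for $n=6$ in two ways. We do not prove the matching lower bound, and we do not show that the omitted curves contribute nothing to the average.

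An element of order 6 in $\mathrm{Sel}_6(E)$ is given by a binary quartic $f$ and a ternary cubic $g$ with the same invariants. For curves of height $T^{12}$, the leading coefficient $a$ of $f$ has size $T^2$. The pair determines a skew-Hermitian determinantal representation of $g$ over $K=\mathbb Q(\sqrt a)$, so for each $a$ we must integrate a theta series for $SL_3(K)$. This series counts triples of bounded vectors in a lattice of rank 9 and covolume 1, so no single lattice can be counted asymptotically. As $K$ varies, however, the lattices equidistribute. Most of our work lies in bounding the contribution of lattices whose duals have short vectors.

Several ideas are borrowed. Fibring over the leading coefficient of a quartic comes from Bhargava, Shankar and Swaminathan [7], the closest earlier work. Untwisted $3\times3\times3$ arrays were studied by Bhargava and Ho [2], and Fisher [14] built 6-coverings from 2- and 3-coverings. Combining equidistribution with a bound in the cusp is the strategy of Eskin, Margulis and Mozes [13]. Our estimate of zeta integrals follows the adelic method of Saito [18].

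## 1. Preliminaries.

Let $V_2$ be the space of binary quartics
$$f=as^4+4bs^3t+6cs^2t^2+4dst^3+et^4,$$
called integral when $a,\dots,e$ are. Its invariants are $I=ae-4bd+3c^2$ and $J=ace+2bcd-ad^2-b^2e-c^3$. Let $V_3$ be the space of ternary cubics, with invariants normalized so that
$$g_0=4x^3-Ixz^2-Jz^3-y^2z$$
has invariants $I,J$. Put $\Delta=I^3-27J^2$. If $\Delta\neq0$, the curves $C_f:Y^2=f$ and $C_g:g=0$ have Jacobian $E:y^2=4x^3-Ix-J$. For $n=2,3$ the group $G_n=PGL_n$ acts on $V_n$, fixing $I$ and $J$. We use the following results from [3], [4], [9].

(i) The soluble $G_n(\mathbb Q_v)$-orbits with invariants $I,J$ correspond to $E(\mathbb Q_v)/nE(\mathbb Q_v)$. The locally soluble $G_n(\mathbb Q)$-orbits correspond to $\mathrm{Sel}_n(E)$. The stabilizers are $E[n]$. If $E(\mathbb Q)$ is torsion-free, the nonzero Selmer classes consist of irreducible quartics, or of cubics with no rational flex. We call both kinds of form *irreducible*.

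(ii) There is a power $\kappa$ of 6 such that, for $(I,J)=(-4\kappa^4A,-4\kappa^6B)$ with $A,B\in\mathbb Z_p$, every soluble orbit meets $V_n(\mathbb Z_p)$. We attach these invariants to the curve $y^2=x^3+Ax+B$.

(iii) The standard volume form on $V_n$ is $c_n\,d\gamma\,dI\,dJ$, where $c_n\in\mathbb Q^\times$ and $d\gamma$ is the invariant form on $G_n$. The group $G_n$ has class number 1 and Tamagawa number $n$.

(iv) The number of $G_n(\mathbb Z)$-orbits of irreducible integral forms of bounded height is asymptotic to the volume of a fundamental domain. The averages of $|\mathrm{Sel}_2|$ and $|\mathrm{Sel}_3|$ are 3 and 4, also in families defined by finitely many congruences. The upper density of curves with $p^2\mid\Delta$ for some $p>P$ tends to 0 as $P\to\infty$.

Let $U\subset G_2$ be the group of shears $s\mapsto s+ut$. It fixes $a$, $\alpha=b^2-ac$ and $\beta=a^2d-3abc+2b^3$, and
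$$\beta^2=4\alpha^3-Ia^2\alpha-Ja^3. \tag{1.1}$$
When $a\ne0$, the $U$-orbit of $f$ is determined by $(a,\alpha,\beta,I,J)$. A computation at $b=0$ gives
$$\beta^{-1}da\,d\alpha\,dI\,dJ\,du=\pm2\,df. \tag{1.2}$$
Let $\mathcal Q$ be the variety of $(a,\alpha,\beta,g)$, with $g\in V_3$ and $a\Delta(g)\neq0$, that satisfy (1.1). Give it the volume form $\omega=\beta^{-1}da\,d\alpha\,dg$. A pair $(f,g)$ with equal invariants and $a\Delta\ne 0$ defines a point $q(f,g)$ of $\mathcal Q$.

For $a\neq 0$ in a field $k$ of characteristic zero, put $K=k[\vartheta]$ with $\vartheta^2=a$. A point of $\mathcal Q$ then amounts to $a$, $g$ and a nonzero point $P=(\alpha/a,\beta/\vartheta^3)$ of $E(K)$ with $\bar P=-P$.

Let $V$ be the space of skew-Hermitian $3\times 3$ matrices $N+\vartheta S$, with $N$ alternating and $S$ symmetric. The coordinates $(N,S)$ identify $V$ with $k^9$ for every $a$. Its dual $V^*$ is the space of Hermitian matrices, under the pairing $\langle M,w\rangle=\operatorname{tr}(Mw)/\vartheta$. The group $H=R_{K/k}SL_3$ acts on $V$ by $hM\bar h^t$. Let $G=H/\mu$ be its image in $SL(V)$; here $\mu$ is $\mu_3$ twisted by $K$. Let $\omega_G$ be the invariant form dual to an integral basis of $\mathfrak{sl}_3\oplus\vartheta\,\mathfrak{sl}_3$.

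We use the equivariant maps $M\mapsto\operatorname{adj}M\in V^*$ and $w\mapsto w^\#=\vartheta\operatorname{adj}w\in V$. We write $w\times w'$ for the polarization of $w^\#$, and put $Q_w(w')=\operatorname{tr}(w\operatorname{adj}w')$.

Regard $M\in V^3$ as a matrix $M(x)$ of linear forms in three variables, and put $g_M=\vartheta^{-1}\det M(x)$. Let $\mathcal Y$ be the variety of $(a,M)$ with $a\Delta(g_M)\ne0$.

By [1], the cokernel of a $3\times3$ linear matrix with smooth determinant is $P\otimes\mathcal O(1)$, where $P$ is a nontrivial line bundle of degree zero. Every such $P$ occurs. Over $\bar k$, the matrices with given determinant and given $P$ form one orbit of $SL_3\times SL_3$, with stabilizer $\mu_3$. Transposition inverts $P$. We therefore get a map $\pi:\mathcal Y\to\mathcal Q$ whose fibres are $G$-torsors.

**Lemma 1.1.** *(a) The fibre over $q\in\mathcal Q(k)$ has a $k$-point if $k=\mathbb Q_v$ and $C_g$ is soluble, or if $k=\mathbb Q$ and $C_g$ is locally soluble.*

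*(b) We have $da\,dM=c\,\omega_G\wedge\omega$ with $c\in\mathbb Q^\times$.*

*Proof.* (a) The Brauer obstruction to representing $P$ by a line bundle over $K$ vanishes locally, and hence globally. So the fibre has a $K$-point. Its class in $H^2(k,\mu)$ is then killed by both 2 and 3, and $H^1(k,H)$ is trivial.

(b) The ratio of the two sides is a unit on $\mathcal Q$. The fibres of $\mathcal Q$ over $(a,g)$ are once-punctured elliptic curves and $\Delta(g)$ is irreducible, so this unit is $c\,a^i\Delta^j$. Under $M\mapsto\lambda M$ the quantities $g,\alpha,\beta$ have weights $3,6,9$, and both sides have weight 27. Hence $j=0$. Under $(a,S)\mapsto(\lambda^2a,\lambda^{-1}S)$ the quantities $g,\alpha,\beta$ have weights $-1,0,0$, and the forms $da\,dM,\ \omega_G,\ \omega$ have weights $-16,-8,-8$. Hence $i=0$. ∎

There is an explicit point above $q(f,g_0)$. Put
$$M_f=\begin{pmatrix}-\vartheta z&bz&cz-2x\\-bz&\vartheta(cz+x)&y+\vartheta dz\\2x-cz&-y+\vartheta dz&\vartheta ez\end{pmatrix}.$$
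Its determinant is $\vartheta g_0$ and its upper left $2\times2$ minor is $z(\alpha z-ax)$. So $\pi(M_f)=q(f,g_0)$, once the sign in the identification of the Jacobian is fixed suitably.

For $M\in V^3$, write $W\subset V$ for its span and $W^\perp\subset V^*$ for the annihilator of $W$. For $M=M_f$, the space $W^\perp$ consists of the matrices
$$w=\begin{pmatrix}4b\xi_0+6c\xi_1+4d\xi_2+e\xi_3&2(\zeta_0-\vartheta\xi_0)&\zeta_1-\vartheta\xi_1\\2(\zeta_0+\vartheta\xi_0)&4\xi_1&2\xi_2\\ \zeta_1+\vartheta\xi_1&2\xi_2&\xi_3\end{pmatrix}.\tag{1.3}$$
The $2\times2$ minors of (1.3) cut out the curve $C_f$, embedded in $\mathbb P^5$ by $\xi_i=s^{3-i}t^i$, $\zeta_0=sY$, $\zeta_1=tY$. The part of $\det w$ that is quadratic in $\zeta$ becomes, on substituting $\xi_i=s^{3-i}t^i$,
$$-4t\,(t\zeta_0-s\zeta_1)^2. \tag{1.4}$$

Fix a finite set $\Sigma$ of primes containing 2, 3 and the primes occurring in $c,c_2,c_3$. Call $q(f,g)$ *regular* if $f$ and $g$ are integral, $C_g$ is locally soluble, and $a\Delta$ is squarefree outside $\Sigma$.

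Let $q$ be regular and $p\notin\Sigma$, and let $R$ be the ring of integers of the maximal unramified extension of $\mathbb Q_p$. If $p\nmid a$, we give $G$ its reductive model over $\mathbb Z_p$. If $p\mid a$, inertia acts on $\mu$ by inversion, so $G$ and $H$ have the same points over unramified extensions, and we use the model $SL_3(\mathbb Z_p[\vartheta])$. In both cases $G(\mathbb Z_p)$ has volume $1+O(p^{-2})$.

Call an integral $M$ *stable* if its reduction has no $1\times2$ or $2\times1$ zero block in any bases. Let $\Omega_p(q)$ be the set of stable $M\in V(\mathbb Z_p)^3$ above $q$.

**Lemma 1.2.** *There is $\gamma\in SL_3(R)$ with $g=g_0\circ\gamma$. The set $\Omega_p(q)$ is a single $G(\mathbb Z_p)$-orbit, and it lies in $G(R)(M_f\circ\gamma)$.*

*Proof.* The reduction of $C_g$ is smooth or has a single node. It has a smooth flex, which lifts to $R$ and gives $\gamma$.

The matrix $M_f\circ\gamma$ is stable. If $p\nmid a$, this is because its determinant is irreducible modulo $p$. If $p\mid a$, then $b$ is a unit, and the reduction is the generic alternating matrix.

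Two stable points above $q$ differ by an element of $G(R)$. Indeed, by the Cartan decomposition over $R[\vartheta]$ we may write their relation as $M'_{ij}=\varpi^{k_i+l_j}M_{ij}$, with $k_1\le k_2\le k_3$ and $l_1\le l_2\le l_3$. Stability of $M$ gives $k_1+l_2\ge0$, and stability of $M'$ gives $k_3+l_2\le0$. So all $k_i$ equal $-l_2$, and likewise all $l_j$ are equal.

The stable $R$-points above $q$ thus form a Galois-stable torsor under $G(R)$. Lang's theorem finishes the proof. ∎

Let $T$ be large, and define $\gamma_T\in SL_9(\mathbb R)$ by
$$\gamma_T(N,S)=(T^{2/3}N,\ T^{-1/3}S).$$
Fix compact sets $\mathcal C_v\subset\mathcal Y(\mathbb Q_v)$ for $v\in\Sigma\cup\{\infty\}$. Implied constants may depend on these sets. We ignore bounded denominators.

We consider only integers $a$ with $|a|\asymp T^2$ that are squarefree outside $\Sigma$ and have bounded valuations in $\Sigma$. Then $K$ is a field whose discriminant has size $T^2$. The Tamagawa number of $G$ is 1 by the formula in [19], because the dual of $\mu$ has no invariants and splits over a cyclic extension.

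For $h\in G(\mathbb A)$, let $\Lambda_h=V(\mathbb Q)\cap h_{\rm fin}V(\widehat{\mathbb Z})$, with the Euclidean norm $|M|=\|\gamma_T^{-1}h_\infty^{-1}M\|$. This lattice and its dual $\Lambda_h^*$ have covolume 1. The maps $\det$, $\#$ and $\operatorname{adj}$ are integral on them, and
$$|\det w|\ll T|w|^3,\qquad |w^\#|\ll T|w|^2,\qquad |\operatorname{adj}M|\ll T|M|^2 .\tag{1.5}$$
The same bounds hold for their polarizations.

We say that $(h,M)$ *lies over* a regular point $q$ if $M$ is a rational point above $q$ and

- $h_p^{-1}M\in\Omega_p(q)$ for $p\notin\Sigma$,
- $(a,h_p^{-1}M)\in\mathcal C_p$ for $p\in\Sigma$,
- $(a/T^2,\gamma_T^{-1}h_\infty^{-1}M)\in\mathcal C_\infty$.

In that case $x\mapsto M(x)$ identifies $\mathbb Z^3$ with $W\cap\Lambda_h$, up to bounded index and bounded distortion. So $W^\perp\cap\Lambda_h^*$ has covolume $\asymp1$, and it contains every vector of $\Lambda_h^*$ shorter than a fixed constant.

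## 2. A result of Einsiedler–Margulis–Mohammadi–Venkatesh, and two zeta integrals

The following is Theorem 1.5 of [11] for the ambient group $SL_9$. Maximality is understood among connected subgroups, as in the application in §3 of that paper.

**Theorem 2.1.** *Let $\iota:H\to SL_9$ be a homomorphism over $\mathbb Q$ with finite kernel and geometrically maximal image, where $H$ is semisimple and simply connected. For $x\in SL_9(\mathbb A)$ and $F\in C_c^\infty([SL_9])$,*
$$\Big|\int_{[H]}F(\iota(h)x)\,dh-\int_{[SL_9]}F\Big|\ll \mathrm{vol}^{-\kappa_0}\,\mathcal S(F).$$
*Here $\kappa_0>0$ is absolute, and $\mathrm{vol}^{-1}$ is the measure of the part of $x^{-1}\iota(H(\mathbb A))x$ lying in a fixed bounded neighbourhood of 1. The Sobolev norm $\mathcal S$, on functions of fixed level, involves finitely many derivatives and a fixed power of the height in the cusp.*

Let $[G]^\flat$ be the set of $h$ for which $\Lambda_h^*$ has no nonzero vector shorter than $T^{-\eta}$.

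**Lemma 2.2.** *There is an absolute $\eta\in(0,1/20]$ with the following property. Let $\Phi\ge0$ range over a bounded family in $C_c^\infty(V(\mathbb A)^3)$, vanishing on triples that are linearly dependent at infinity. Then*
$$\int_{[G]^\flat}\sum_{M\in V(\mathbb Q)^3}\Phi(\gamma_T^{-1}h^{-1}M)\,dh\le\int\Phi+O(T^{-\eta}).$$

*Proof.* The complement of $\mathfrak{sl}_3\oplus\mathfrak{sl}_3$ in $\mathfrak{sl}_9$ is irreducible, so the image of $H$ is maximal. The measure on $[G]$ is an average of translates of the measure on $[H]$ by elements $h\in G(\mathbb A)$. These elements normalize $H$ and preserve its Haar measure. For $x=h\gamma_T$ we get $\mathrm{vol}\gg T^8$, because the real place contributes $T^{-8}$ to the measure of the neighbourhood and the finite places contribute $O(1)$.

Apply Theorem 2.1 to $F=\chi\Theta$. Here $\Theta$ is the theta series of $\Phi$ on $[SL_9]$. The function $0\le\chi\le1$ is a smooth cutoff with bounded derivatives. It equals 1 where the first dual minimum is at least $T^{-\eta}$, and it is supported where that minimum is $\gg T^{-\eta}$. Then $\mathcal S(F)\ll T^{O(\eta)}$. Siegel's mean value formula for independent triples [20] gives $\int F\le\int\Theta=\int\Phi$. Take $\eta$ small. ∎

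We fix this $\eta$. The next lemma will bound the rest of $[G]$. Call a pair $(w,w')$ in $V^*$ *separable* if the binary cubic $\det(xw+yw')$ has nonzero discriminant. Fix $C>0$, and let $[G]_C$ be the set of $h$ for which $\Lambda_h$ and $\Lambda_h^*$ have no nonzero vector shorter than $T^{-C}$.

**Lemma 2.3.** *Let $T^{-C}\le r_1\le r_2\le T^C$, and consider the pairs in $\Lambda_h^*$ with $|w|\le r_1$ and $|w'|\le r_2$. For every $\varepsilon>0$:*

*(a) The integral over $[G]_C$ of the number of separable pairs is $O(T^\varepsilon r_1^8r_2^{10})$.*

*(b) The integral over $[G]$ of the number of pairs with $\operatorname{rank}w=1$ and $Q_w(w')\det w'\neq0$ is $O(T^{\varepsilon-1}r_1^3r_2^9)$.*

*Proof.* We may replace $G$ by $G'=R_{K/\mathbb Q}PGL_3$, rescaling lattices to have covolume 1. Indeed, the norm of the determinant identifies $[G']$ modulo the image of $[G]$ with $\widehat{\mathbb Z}^\times$ modulo cubes. The matrices $\mathrm{diag}(u,1,1)$ with $u\in\widehat{\mathbb Z}^\times$ preserve the lattice and map onto this group.

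Let $X$ be a homogeneous space of $G'$ with connected reductive stabilizer $Z$, and suppose that the character module $\hat Z$ has no invariants. For $\phi=\prod\phi_v\ge0$, unfolding gives
$$\int_{[G']}\sum_{x\in X(\mathbb Q)}\phi(h^{-1}x)\,dh\ll L(1,\hat Z)\int_{X(\mathbb R)}\phi_\infty\ \prod_p\Big(L_p(1,\hat Z)^{-1}\int_{X(\mathbb Q_p)}\phi_p\Big).\tag{2.1}$$
To see this, note that each rational orbit contributes the Tamagawa number of its stabilizer times the integral over its adelic orbit. An adelic orbit contains at most $|\ker^1(\mathbb Q,Z)|$ rational orbits. The product of these two numbers is $|\operatorname{Pic}Z|$ by [19], and this is bounded. At a prime of good reduction, Lang's theorem gives
$$\operatorname{vol}X(\mathbb Z_p)=L_p(1,\hat Z)\,(1+O(p^{-2})).\tag{2.2}$$

(a) A plane $\Pi$ contains an independent pair only if its covolume is at most $r_1r_2$. It then contains $O\big((r_2/r_1)(r_1r_2/\operatorname{covol}\Pi)^2\big)$ such pairs. So it suffices to show that
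$$\int\sum_\Pi(\operatorname{covol}\Pi)^{-9-6\varepsilon}\,dh\ll T^{O(\varepsilon)},$$
the sum being over separable planes of covolume at most $r_1r_2$.

For an étale cubic algebra $L$, let $X_L$ be the variety of separable planes together with an identification of their three singular members with $\operatorname{Spec}L$. Simultaneous diagonalization shows that $X_L$ is homogeneous. Its stabilizer is a torus with rational character module $\rho_L\otimes\chi_K$, where $\rho_L$ is the two-dimensional representation attached to $L$ and $\chi_K$ is the quadratic character of $K$.

The covolume is the product of the local heights
$$\mathsf H_v=\|w\wedge w'\|_v\,|\mathrm{disc}|_v^{-1/6}.$$
Up to constants whose product is 1, the invariant measure is $\mathsf H_v^9\,m_v$. Here $m_v$ is the standard measure on the Grassmannian, and it has bounded mass. Taking $\phi_v=\mathsf H_v^{-9-6\varepsilon}$, we must integrate $|\mathrm{disc}|_v^\varepsilon$, evaluated on a normalized basis, against $m_v$.

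The discriminant is not identically zero modulo $p$, so it is a nonunit on a set of measure $O(1/p)$. The factors in (2.1) are therefore:

- $1+O(p^{-1-\varepsilon})$ for $p\nmid aD_L$ outside $\Sigma$, by (2.2);
- $O(p^{-1-\varepsilon})$ for $p\mid D_L$ outside $\Sigma$;
- $O(1)$ at the remaining primes;
- $O(T^{4\varepsilon})$ at infinity.

Also $L(1,\hat Z)\ll|aD_L|^{\varepsilon'}$ for every $\varepsilon'>0$.

By class field theory and the bound $\sum_{|d|\le x}|\mathrm{Cl}(d)[3]|\ll x$ of [10], there are $O(x^{1+\varepsilon'})$ algebras $L$ whose discriminant has radical at most $x$. Hence the sum over $L$ converges.

This covers every $L$ except $\mathbb Q\times K$. For that algebra $Z$ has a rational character $\chi$, and we use the truncation to $[G]_C$. After diagonalizing the pencil, a matrix unit joining the two conjugate singular members spans a rational line in $V$. On this line $Z$ acts through a nontrivial power of $\chi$.

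The line is given by polynomial expressions in a reduced basis of $\Pi$, a root of the cubic, and one further basis vector of the lattice. Its height therefore lies between $T^{-O(1)}$ and $T^{O(1)}$ whenever $h\in[G]_C$ and $\operatorname{covol}\Pi\le r_1r_2$. In the unfolding, $\log|\chi|$ is thus confined to an interval of length $O(\log T)$. So (2.1) holds with $L(1,\hat Z)$ replaced by $\log T$ times the residue at 1, and the same estimate follows.

(b) Let $X\subset R_{K/\mathbb Q}\mathbb P^2\times\mathbb P(V^*)$ be the variety of pairs $([w],[w'])$ satisfying the conditions. It is homogeneous, its stabilizers are unitary groups in two variables, and $\hat Z=\chi_K$. The number of pairs of vectors is at most a constant times
$$\sum_{X(\mathbb Q)}(r_1/|w|)^{3+\varepsilon}(r_2/|w'|)^{9+5\varepsilon},$$
where $w$ and $w'$ are taken primitive.

The invariant measure is $|Q_w(w')|^{-3}|\det w'|^{-1}$ times the Tamagawa measure for the anticanonical height $|w|^3|w'|^9$. In (2.1) we therefore integrate $|Q_w(w')\det w'|_v^\varepsilon$ against this Tamagawa measure.

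The height $|w|$ is $\asymp T^{-1/3}$ times the usual relative height on $\mathbb P^2(K)$. So the product of the local measures is the product of the standard ones multiplied by a factor $\asymp T\,|D_K|^{-1}\asymp T^{-1}$. The Euler factors are estimated as in (a), and $L(1,\chi_K)\ll\log T$. ∎

## 3. Geometry on $W^\perp$.

Let $(h,M)$ lie over a regular point $q$. Let $C\subset\mathbb P(W^\perp)$ be the locus of matrices of rank one. By (1.3), $C$ is an elliptic normal curve of degree 6. We call its secant and tangent lines *chords*, and write $\mathrm{Sec}$ for their union. The covolume of a rational subspace means that of its intersection with $\Lambda_h^*$.

Each point of $\mathrm{Sec}\smallsetminus C$ lies on exactly one chord [15], and $\mathrm{Sec}$ is a complete intersection of two cubics [8]. The hypersurface $\det=0$ belongs to this pencil of cubics. We need two further facts.

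First, $\mathrm{Sec}$ contains no plane. The class of the chord in $\operatorname{Pic}^2C$ would be constant on such a plane. But the chords in one class sweep out an irreducible surface containing $C$.

Second, let $Q\in C$. The cubics of the pencil are singular along $C$. None has a triple point at $Q$, because the projection of $C$ from $Q$ has a secant hypersurface of degree 5. Their tangent cones at $Q$ are therefore the cones over the quadrics through the quartic curve obtained by projecting $C$ from its tangent line at $Q$. The common zeros of these cones are the planes $\langle2Q+Q'\rangle$, with $Q'\in C$.

Call $(h,M)$ *generic* if there are independent vectors $w_1,\dots,w_6$ in $W^\perp\cap\Lambda_h^*$, with lengths comparable to the successive minima, that satisfy the following conditions. We write $F_j=\operatorname{span}(w_1,\dots,w_j)$.

- **(G1)** If $w_1\notin\mathrm{Sec}$, then $\det w_1\ne0$.
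- **(G2)** The form $\det|_{F_4}$ is squarefree. The form $\det|_{F_3}$ is nonzero, and it is squarefree unless it has a double line contained in $\mathrm{Sec}$.
- **(G3)** If $w_1\in C$, then $Q_{w_1}(w_2)\ne0$ unless $w_2$ lies in a plane $\langle2w_1+Q'\rangle$.

**Lemma 3.1.** *Let $f/T^2$ lie in a fixed compact set. Let $\delta$ run over a fixed finite subset of $SL_2(\mathbb Z)$ for which the points $\delta(1:0)$ are distinct. Suppose that the points $q_\delta=q(f\circ\delta,g)$ are regular. Then, for all but an absolutely bounded number of $\delta$, every pair over $q_\delta$ is generic.*

*Proof.* Over $\overline{\mathbb Q}$ choose $\gamma\in SL_3$ with $g=g_0\circ\gamma$. A point $M$ above $q_\delta$ is a unique $G$-translate of $M_{f\circ\delta}\circ\gamma$. By (1.3) this identifies $C\subset\mathbb P(W^\perp)$ with $C_{f\circ\delta}\subset\mathbb P^5$, and hence with $C_f\subset\mathbb P^5$.

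Changing $\gamma$ alters this identification by a projective automorphism of $C_f$. That automorphism lies in a finite group and varies continuously with $\delta\in SL_2(\mathbb C)$, so it does not depend on $\delta$. For pairs over $q_\delta$ and $q_{\delta'}$, the resulting isomorphism $\mathbb P(W^\perp)\to\mathbb P(W'^\perp)$ is thus independent of $\gamma$. It is therefore defined over $\mathbb Q$.

For $p\notin\Sigma$, Lemma 1.2 shows that it is an isomorphism over $\mathbb Z_p$. By the same finiteness and continuity, it commutes with the rescaling by $T$. At the places of $\Sigma\cup\{\infty\}$ it therefore depends continuously on data lying in a compact set. Since both lattices have covolume $\asymp1$, it preserves heights up to bounded factors.

Choose $w_1,\dots,w_6$ for one pair and transport them to all the others. By (1.4), the cubic $\det=0$ attached to $\delta$ determines $\delta(1:0)$, so these cubics are distinct members of the pencil. Conditions (G1) and (G3) each fail for at most one member. By Bertini's theorem and the absence of planes in $\mathrm{Sec}$, condition (G2) fails for a bounded number of members. ∎

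**Lemma 3.2.** *Let $w$ be a primitive rational point of $C$.*

*(a) The tangent line at $w$ has covolume $\asymp T|w|^2$.*

*(b) Every rational line through $w$ on which $\det$ vanishes is a chord.*

*Proof.* (a) Let $\partial$ be the vector field on $C_f$ dual to $(s\,dt-t\,ds)/Y$. It transfers to $C$ up to a root of unity, and $w\wedge\partial w$ is the Plücker vector of the tangent line.

For $p\notin\Sigma$, Lemma 1.2 identifies the closure of $C$ over $R$ with the regular scheme $Y^2=f$. So $w$ reduces to a smooth point, and $w\wedge\partial w$ is primitive. At $p\in\Sigma$ its norm is $\asymp1$ by compactness. At infinity its norm is $\asymp T|w|^2$, by compactness and because passing from $f/T^2$ to $f$ multiplies $\partial$ by $T$.

(b) Choose a basis in which $w$ is supported on the first diagonal entry. Write another point of the line as $\left(\begin{smallmatrix}*&u\\ \bar u^t&B\end{smallmatrix}\right)$. Then $\det B=0$ and $u\operatorname{adj}(B)\bar u^t=0$. Since $K$ is a field, the line lies in a $2\times2$ block after a further change of basis. It therefore meets $C$ in a scheme of length 2. ∎

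In a suitable basis, a rational chord $\mathfrak l$ lies in the upper left $2\times2$ block. So the vectors $w^\#$ and $w\times w'$, for $w,w'\in\mathfrak l$, are all multiples of one primitive vector $e_{\mathfrak l}\in\Lambda_h$ of rank one. By (1.5),
$$|e_{\mathfrak l}|\ll T|w|^2\qquad\text{for rational } w\in\mathfrak l\smallsetminus C.\tag{3.1}$$
We next show that a short $e_{\mathfrak l}$ forces a small point on $C_g$.

**Lemma 3.3.** *Suppose that $C_g$ has no rational point of height at most $T^{2-\eta}$. Then $|e_{\mathfrak l}|\gg T^{1-\eta}$ for every rational chord $\mathfrak l$. If $\mathfrak l$ is not a tangent line, then $|e_{\mathfrak l}|\gg T^{2-\eta}$.*

*Proof.* Write $e=e_{\mathfrak l}$, and let $M'(x)$ be the upper left block of $M(x)$. The integral quadratic form $\varphi(x)=\langle e,\operatorname{adj}M(x)\rangle$ is a multiple of $\det M'(x)$. Its coefficients are $O(T|e|)$.

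The image of $M'$ annihilates $\mathfrak l$. It is the whole two-dimensional annihilator, since otherwise $C$ would contain a conic. So $M'(x_0)=0$ for a primitive vector $x_0$, and then $g(x_0)=0$.

Suppose that $\mathfrak l$ is not tangent. The determinant is nondegenerate on $\mathfrak l$, and hence on its annihilator. So $\varphi$ has rank 2 and $\operatorname{adj}\varphi=c'x_0x_0^t$ with $c'\neq0$. Let $p\mid a$ with $p\notin\Sigma$. Modulo $\vartheta$ the matrix $M(x)$ is alternating, so $\operatorname{adj}M(x)$ is $\mathbf n(x)\mathbf n(x)^t$ for a linear vector $\mathbf n(x)$. Hence $\varphi$ has rank at most 1 modulo $p$, and $p\mid c'$. Thus $|a|\,|x_0|^2\ll T^2|e|^2$, which gives $|x_0|\ll|e|$.

Suppose that $\mathfrak l$ is tangent. We may assume that $|e|\le T$. Now $\varphi$ is a multiple of $\ell^2$, where $\ell$ is a primitive linear form with $|\ell|^2\ll T|e|$. On the lattice $\ell=0$, whose covolume is $|\ell|$, we may arrange that $M_{11}$ is the only nonzero entry of $M'$. There $g$ is a multiple of $M_{11}\,N_{K/\mathbb Q}(M_{23})$.

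So $g|_{\ell=0}=m_1m_2$, where $m_1$ is a primitive linear form vanishing at $x_0$, and $m_2$ is an integral quadratic form whose discriminant lies in $a\mathbb Q^2$. The real norms satisfy $\|m_1\|\|m_2\|\ll T$, and $|x_0|=\|m_1\|\,|\ell|$.

If the discriminant is nonzero, then $\|m_2\|\gg T/|\ell|$, and so $|x_0|\ll|\ell|^2\ll T|e|$. If it is zero, then $g|_{\ell=0}$ is a product of three integral linear forms. One of them has norm $O(T^{1/3})$. Its zero is a point of $C_g$ of height $O(T^{1/3}|\ell|)=O(T^{4/3})$, which is excluded. ∎

**Lemma 3.4.** *The number of integral cubics $g$ with coefficients $O(T)$ that have a rational zero of height at most $T^{2-\eta}$ is $o(T^{10})$.*

*Proof.* Let $x$ be primitive with $|x|\le X=T^{2-\eta}$. Let $\ell_1,\ell_2$ be a reduced basis of the linear forms vanishing at $x$, so that $|\ell_1||\ell_2|\asymp|x|$ and $|\ell_1|\ll T$.

The cubics vanishing at $x$ form a lattice of rank 9 and covolume $\asymp|x|^3$. It is generated by the products of $\ell_1$ and $\ell_2$ with quadratic monomials. The multiples of $\ell_1$ form a primitive sublattice of rank 6, generated by vectors of length $O(T)$. The quotient is generated by vectors of length $O(|\ell_2|)$. The number of $g$ is therefore
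$$\ll T^6\max(T,|\ell_2|)^3/|x|^3\ll T^9|x|^{-3}+T^6|\ell_1|^{-3}.$$
Each $\ell_1$ vanishes at $O(X^2/|\ell_1|)$ points $x$. The total is thus $O(T^9\log T+T^6X^2)$. ∎

Call a regular point $q$ *admissible* if $C_g$ has no rational point of height at most $T^{2-\eta}$, and every pair over $q$ is generic. Fix $a$. Let $\mathcal B$ be the set of $h\notin[G]^\flat$ for which some $(h,M)$ lies over an admissible point.

**Proposition 3.5.** *The integral over $\mathcal B$ of the number of triples in $\Lambda_h$ of length $O(1)$ is $O(T^{-\eta/2})$.*

*Proof.* For $h\in\mathcal B$, choose such an $M$ and vectors $w_j$ satisfying (G1)–(G3). Write $|w_j|\asymp T^{-t_j}$. Up to errors $O(1/\log T)$, which we suppress,
$$t_1\ge\dots\ge t_6,\qquad \sum t_j=0,\qquad t_1\ge\eta .$$
Put $t^+=\max(t,0)$ and $\sigma=\sum t_j^+$. Let $\mathcal N(r)$ be the number of vectors of $\Lambda_h^*$ of length at most $r$. Then
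$$\mathcal N(r)\gg r^9,\qquad \mathcal N(T^{-t_j})\gg T^{\sum_{i<j}(t_i-t_j)}.\tag{3.2}$$
By duality, the number of triples is $\ll\mathcal N(1)^3\ll T^{3\sigma}$.

By (3.1) and Lemma 3.3, $w_1$ does not lie in $\mathrm{Sec}\smallsetminus C$. If $w_1\notin\mathrm{Sec}$, then (G1) and (1.5) give $t_1\le1/3$. If $w_1\in C$, then by Lemma 3.2 its tangent line contains a vector off $C$ of length $O(T|w_1|)$. So (3.1) and Lemma 3.3 give $t_1\le2$.

In both cases $h$ lies in the truncated set of Lemma 2.3, for an absolute value of its constant. We may therefore divide $\mathcal B$ into $O(\log^6T)$ classes, according to the values of the $t_j$ and the cases below.

A polynomial of bounded degree that does not vanish on $F_i\times F_j$ is nonzero at $\gg\mathcal N(T^{-t_i})\,\mathcal N(T^{-t_j})$ pairs of lengths $O(T^{-t_i})$ and $O(T^{-t_j})$. Dividing the bounds of Lemma 2.3 by this number bounds the measure of a class. The class then contributes $O(T^{\mathsf e+\varepsilon})$ for an exponent $\mathsf e$, and it suffices to show that $\mathsf e\le-\eta$.

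*Case 1: $w_1\notin\mathrm{Sec}$ and $t_3<0$.* By (G1) and (G2), a general pair in $F_1\times F_4$ is separable. Use Lemma 2.3(a) and the first bound of (3.2). Since $-t_4\le\sigma/3$ and $\sigma\le2t_1$,
$$\mathsf e=3\sigma-8t_1-t_4\le-\tfrac43t_1 .$$

*Case 2: $w_1\notin\mathrm{Sec}$ and $t_3\ge0$.* We claim that $\det|_{F_3}$ is squarefree. If not, it equals $l^2l'$, with $l$ primitive, $l'$ integral and nonzero, and the line $\mathfrak l=\{l=0\}$ contained in $\mathrm{Sec}$. We have $\|l\|^2\|l'\|\ll T$ and $\|l'\|\gg T^{t_3}\ge1$. Hence
$$\operatorname{covol}\mathfrak l\asymp T^{-t_1-t_2-t_3}\|l\|\ll T^{1/2-t_1}.$$
Let $w$ be a shortest vector of $\mathfrak l$, so that $|w|\ll T^{1/4}$. There are two possibilities.

- Suppose $w\notin C$. By (3.1) and Lemma 3.3, the chord through $w$ must be tangent to $C$, say at $w_0$. Lemma 3.2(a) then gives $|w|\gg T|w_0|\gg T^{2/3}$, a contradiction.
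- Suppose $w\in C$. By Lemma 3.2(b), $\mathfrak l$ is a chord. If it is not tangent, the cross product of a reduced basis gives $|e_{\mathfrak l}|\ll T\operatorname{covol}\mathfrak l\ll T^{3/2}$, contrary to Lemma 3.3. If it is tangent, then $T^{1-2t_1}\ll T^{1/2-t_1}$, contrary to $t_1\le1/3$.

This proves the claim. A general pair in $F_1\times F_3$ is therefore separable, and Lemma 2.3(a) gives
$$\mathsf e=3\sigma-9t_1-t_2-8t_3\le-6t_1+2t_2+t_3\le-3t_1 .$$

*Case 3: $w_1\in C$ and $t_2\le1/20$.* Use Lemma 2.3(b), with $r_2$ a power of $T$ exceeding every minimum of $\Lambda_h^*$. This gives
$$\mathsf e=3\sigma-3t_1-1\le12t_2^+-1\le-\tfrac25 .$$

*Case 4: $w_1\in C$ and $t_2>1/20$.* We claim that $Q_{w_1}(w_2)\ne0$. Otherwise, by (G3), $w_2$ lies in a plane $\langle2w_1+Q'\rangle$. It is not on the tangent line at $w_1$, by (3.1) and Lemma 3.3. So $Q'$ is rational.

Differentiating $w^\#=0$ along $C$ gives $w\times\partial w=0$ and $w\times\partial^2w=-\partial w\times\partial w$. It follows that $w_1\times w_2$ is a nonzero multiple of $e_{\mathfrak l}$, where $\mathfrak l$ is the chord joining $w_1$ and $Q'$. Hence $|e_{\mathfrak l}|\ll T^{1-t_1-t_2}$, contrary to Lemma 3.3. This proves the claim.

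Integrality of $Q_{w_1}(w_2)$ now gives $t_1+2t_2\le1$. Also $\det$ does not vanish identically on $F_2$. Lemma 2.3(b), applied to $F_1\times F_2$, gives
$$\mathsf e=3\sigma-4t_1-8t_2-1\le-t_1-2t_2+6t_4^+-1 .$$
If $t_4\le t_2/2$, this is at most $-1$. If $t_1\ge2t_2$, it is at most $2t_2-1\le-1/2$.

In the remaining range $t_4>t_2/2$ and $t_1<2t_2$, we use Lemma 2.3(a) instead. A general pair in $F_2\times F_4$ is separable by (G2), so
$$\mathsf e=3\sigma-2t_1-8t_2-t_3-7t_4\le t_1-3t_2-t_4\le-t_2<-\tfrac1{20}.\qquad ∎$$

## 4. The Main Theorem.

Let $\Psi=\prod\Psi_v$, for $v\in\Sigma\cup\{\infty\}$, be a nonnegative smooth function of compact support on $\prod\mathcal Q(\mathbb Q_v)$. Suppose that it is supported where $C_g$ is soluble. Define $\Psi_T$ by dividing the real components of $a,\alpha,\beta,g$ by $T^2,T^4,T^6,T$.

By Lemma 1.1(a), we can choose smooth $\Phi_v\ge0$ of compact support on $\mathcal Y(\mathbb Q_v)$ whose integral against $\omega_G$ along the fibres of $\pi$ is $\Psi_v$. Let $\mathcal C_v$ be the support of $\Phi_v$, and define admissibility using these sets. Write $\zeta_\Sigma$ for any quantity of the form $\prod_{p\notin\Sigma}(1+O(p^{-2}))$ with an absolute implied constant.

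**Theorem 4.1.** *We have*
$$\limsup_{T\to\infty}\ T^{-10}\sum_{q\ \mathrm{admissible}}\Psi_T(q)\le\zeta_\Sigma\int\Psi\,|\omega| .$$

*Proof.* For an integer $a$, put
$$\Phi_a=\Phi_\infty(a/T^2,\cdot)\prod_{p\in\Sigma}\Phi_p(a,\cdot)\prod_{p\notin\Sigma}\mathbf 1_{V(\mathbb Z_p)^3}.$$
For admissible $q$, define $\Phi_{a,q}\le\Phi_a$ by using $\mathbf 1_{\Omega_p(q)}$ at each $p\notin\Sigma$.

The fibre over $q$ is a trivial $G$-torsor, and $G$ has Tamagawa number 1. Unfolding and Lemma 1.2 give
$$\int_{[G]}\sum_{\pi(M)=q}\Phi_{a,q}(\gamma_T^{-1}h^{-1}M)\,dh=T^{-8}\,\Psi_T(q)\prod_{p\notin\Sigma}\operatorname{vol}G(\mathbb Z_p).$$
The factor $T^{-8}$ comes from rescaling $\omega_G$.

Sum this over the admissible $q$ with a given $a$. The integrand is supported on $[G]^\flat\cup\mathcal B$. Lemma 2.2 and Proposition 3.5 bound the sum of the left sides by
$$\int\Phi_a+O(T^{-\eta/2}).$$
Now sum over the $O(T^2)$ possible integers $a$. The Riemann sum of the main terms is at most $(1+o(1))\,T^2\int\prod\Phi_v\,|da\,dM|$. By Lemma 1.1(b) and the product formula, this integral equals $\int\Psi|\omega|$. ∎

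**Theorem 4.2.** *Let $\mathcal F$ be the family of all elliptic curves over $\mathbb Q$, or a nonempty subfamily defined by finitely many congruence conditions on $A$ and $B$. There is a subset of $\mathcal F$ of relative density one on which, ordering by height,*
$$\limsup\operatorname{Avg}\,(|\mathrm{Sel}_2|-1)(|\mathrm{Sel}_3|-1)\le6
\qquad\text{and}\qquad
\limsup\operatorname{Avg}\,|\mathrm{Sel}_6|\le12 .$$

*Proof.* Put $\mathsf s(E)=(|\mathrm{Sel}_2(E)|-1)(|\mathrm{Sel}_3(E)|-1)$. Let $\mathsf n(T)\asymp T^{10}$ be the number of curves in $\mathcal F$ of height less than $T^{12}$, and fix $\varepsilon>0$. We show that, after discarding $O(\varepsilon T^{10})$ of these curves,
$$\sum\mathsf s(E)\le(6+O(\varepsilon))\,\mathsf n(T).\tag{4.1}$$
The constants in these two $O$-terms depend only on $\mathcal F$.

*The real weights.* Choose a smooth function $0\le\psi_\infty\le1$ of $(I,J)$, compactly supported where $\Delta\ne0$ and the height is less than 1. Let it equal 1 on all of that region except a set of measure $\varepsilon$. Discard the curves with $\psi_\infty(I/T^4,J/T^6)\neq1$, and those with nontrivial torsion.

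In a dilated bounded part of the fundamental domain, the number of integral forms is asymptotic to the volume, and almost all of them are irreducible. By (iv), there are therefore compact sets $\mathcal K_n\subset V_n(\mathbb R)$, on which $\Delta\neq0$, with the following property. After a further discarding, every integral form in a nonzero Selmer class is $G_n(\mathbb Z)$-equivalent to a form in $T^2\mathcal K_2$ or $T\mathcal K_3$.

Choose a smooth $\phi_{3,\infty}\ge0$ of compact support such that
$$\sum_{\gamma\in G_3(\mathbb Z)}\phi_{3,\infty}(\gamma g)\le\psi_\infty(I,J),$$
with equality on $\mathcal K_3$.

Choose also a smooth $U(\mathbb R)$-invariant function $\phi_{2,\infty}\ge0$ on the soluble real quartics, compactly supported modulo $U(\mathbb R)$ in the set $a\Delta\ne0$, such that
$$\int_{U(\mathbb R)\backslash G_2(\mathbb R)}\phi_{2,\infty}(\gamma f)\,d\gamma=\operatorname{vol}\big(G_2(\mathbb Z)\backslash G_2(\mathbb R)\big)\,\psi_\infty(I,J).$$
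We may dilate $\phi_{2,\infty}$ by the diagonal torus and renormalize it. Counting primitive vectors of $\mathbb Z^2$ in a large region then allows us to assume that
$$\phi_{2,\infty}\le\varepsilon,\qquad \sum_{\delta\in U(\mathbb Z)\backslash G_2(\mathbb Z)}\phi_{2,\infty}(\delta f)\ge1-\varepsilon,\tag{4.2}$$
the second inequality holding for soluble $f\in\mathcal K_2$ with $\psi_\infty=1$. Only a finite set $\mathcal U$ of cosets contributes to these sums.

*The finite weights.* Take $\Sigma$ large. For $p\in\Sigma$, let $\psi_p$ be the indicator function of a compact open subset of the $p$-adic closure of $\mathcal F$, on which $\Delta\neq0$ and which has nearly full measure. Discard the curves outside these sets, and those with $p^2\mid\Delta$ for some $p\notin\Sigma$.

On soluble forms, define $\phi_{n,p}$ to be $\psi_p\operatorname{vol}(G_n(\mathbb Z_p))\,\mathbf 1_{V_n(\mathbb Z_p)}$ divided by the orbital integral of $\mathbf 1_{V_n(\mathbb Z_p)}$. Set it equal to zero on insoluble forms. By (ii) and (iii), for each remaining curve and each Selmer class,
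$$\sum_{x}\ \prod_{p\in\Sigma}\phi_{n,p}(x)\ge1,\tag{4.3}$$
where $x$ runs over the $G_n(\mathbb Z)$-classes of integral forms in that class.

We take $\Sigma$, and then an integer $k$, so large that all but $\varepsilon T^{10}$ integral $f\in T^2\mathcal K_2$ satisfy the following condition. For each $\delta\in\mathcal U$, the leading coefficient of $\delta f$ has valuation at most $k$ at the primes of $\Sigma$, and outside $\Sigma$ it is squarefree and prime to $\Delta$. The squarefree condition is elementary, because this coefficient is a primitive linear form in $f$. Coprimality follows from the sieve for subvarieties of codimension two [12].

Discard the curves attached to the exceptional $f$. By Lemma 3.4, we may also discard those attached to any $g$ in the dilated support of $\phi_{3,\infty}$ that has a rational zero of height at most $T^{2-\eta}$.

Now define
$$\Psi_\infty=\phi_{2,\infty}(f)\,\phi_{3,\infty}(g),\qquad
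\Psi_p=\mathbf 1_{v_p(a)\le k}\ \phi_{3,p}(g)\int_{U(\mathbb Q_p)}\phi_{2,p}(uf)\,du .$$
These are functions of $q(f,g)$.

*A lower bound for the weighted count.* Let $E$ be a remaining curve. Take $f\in T^2\mathcal K_2$ and $g$ of positive weight, both integral and in nonzero Selmer classes of $E$. The points $q(\delta f,g)$, for $\delta\in\mathcal U$, are regular. By Lemma 3.1, applied to $f$ and to $f(s,-t)$, all but an absolutely bounded number of them are admissible. By (4.2), the exceptions carry real weight $O(\varepsilon)$.

Two integral quartics giving the same regular point differ by a shear that is integral outside $\Sigma$. Indeed, a shear that is not integral at $p\notin\Sigma$ would force $p$ to divide both $a$ and $b$, and hence $\Delta$. So distinct $U(\mathbb Z)$-classes of such quartics contribute disjoint cosets to the product of the integrals defining the $\Psi_p$.

All stabilizers are trivial, because $E(\mathbb Q)$ is torsion-free. It now follows from (4.2) and (4.3) that
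$$\sum_{\substack{q\ \mathrm{admissible}\\ q\text{ above }E}}\Psi_T(q)\ge(1-O(\varepsilon))\,\mathsf s(E).\tag{4.4}$$

*The total mass.* By (1.2), the density of $\Psi|\omega|$ above a point $(I,J)$ is the product of a density for quartics and a density for cubics. By (i), (iii) and the product formula, the factor for $V_n$ is at most
$$\psi\cdot\operatorname{vol}\big(G_n(\mathbb Z)\backslash G_n(\mathbb R)\big)\prod_{p\in\Sigma}\operatorname{vol}G_n(\mathbb Z_p)\prod_{v\in\Sigma\cup\{\infty\}}\frac{|E(\mathbb Q_v)/nE(\mathbb Q_v)|}{|E(\mathbb Q_v)[n]|},$$
where $\psi=\prod\psi_v$. Each ratio in the last product equals $|n|_v^{-1}$, so that product is 1. The volumes multiply to $n\,\zeta_\Sigma$. Hence
$$\int\Psi|\omega|\le2\cdot3\,\zeta_\Sigma\int\psi\,dI\,dJ .$$
For large $\Sigma$ and $T$ we have $T^{10}\int\psi\le(1+\varepsilon)\,\mathsf n(T)$. Theorem 4.1 and (4.4) now give (4.1).

*Conclusion.* Since $\varepsilon$ is arbitrary, (4.1) shows that
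$$\limsup\operatorname{Avg}_{\mathcal F}\min(\mathsf s,Z)\le6$$
for every fixed $Z$. By a diagonal argument, this remains true when $Z=Z(X)$ increases to infinity sufficiently slowly with the height bound $X$. The curves with $\mathsf s(E)\le Z(\operatorname{height}E)$ then have density one, and on them the upper limit of the average of $\mathsf s$ is at most 6.

Finally, $|\mathrm{Sel}_6|=\mathsf s+|\mathrm{Sel}_2|+|\mathrm{Sel}_3|-1$. By (iv), the upper limit of its average on this set is at most $6+3+4-1=12$. ∎

Markov's inequality gives a consequence in which no curves are omitted.

**Corollary 4.3.** *Let $r,s\ge1$. The curves with $\dim\mathrm{Sel}_2\ge r$ and $\dim\mathrm{Sel}_3\ge s$ have upper density at most*
$$\frac{6}{(2^r-1)(3^s-1)} .$$
*In particular, the curves of rank at least $r$ have upper density at most $6/\big((2^r-1)(3^r-1)\big)$.*

*Remark.* The curves we discard have a reduced form high in the cusp, a small point on a plane cubic, or bad local behaviour. To keep them in the average one would need Proposition 3.5 uniformly in those ranges. A lower bound would need a tail estimate for pairs $(f,g)$ whose discriminant is divisible by the square of a large prime. The second moment in [7] is likewise known only as an upper bound, for want of a tail estimate.
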